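\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath,enumitem}

\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\iprod}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arcosh}{arcosh}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
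\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exple}[thm]{Example}
\newtheorem{asm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)},leftmargin=9mm}

\begin{document}

\title{The subspace perturbation problem for operator matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the subspace perturbation problem of Kostrykin, Makarov and Motovilov in both its general and its off-diagonal form. Let the spectrum of a self-adjoint operator consist of two parts at distance $d$, which may interlace arbitrarily. We show that a perturbation $V$ with $\norm{V}<d/2$, self-adjoint or not, turns the corresponding spectral subspaces by an angle of at most $\pi\norm{V}/(2d)$. This bound is attained for every value of $\norm{V}$. If $V$ is self-adjoint and off-diagonal, the spectral subspaces remain graphs up to the optimal threshold $\sqrt3\,d/2$.

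As a consequence, operator matrices with interlacing diagonal spectra are block diagonalised, and their Schur complements are factorised, under optimal conditions on the coupling. We also find the optimal threshold for positive matrices whose coupling is defined only in a distributional sense. The main tool is a non-linear version of Bohr's inequality.
\end{abstract}

\maketitle

\section{Introduction}

Much of the spectral theory of an operator matrix
\begin{equation}\label{eq:matrix}
\Aa=\begin{pmatrix}A&B\\C&D\end{pmatrix}\quad\text{in}\quad\Hh=\Hh_1\oplus\Hh_2
\end{equation}
rests on its Schur complement
\[
S(\lambda)=A-\lambda-B(D-\lambda)^{-1}C,\qquad\lambda\in\rho(D).
\]
Gerhat \cite{Ge} established the equivalence of the spectra of $\Aa$ and $S(\cdot)$ under very weak assumptions on the entries. Such an equivalence concerns one $\lambda$ at a time, and it trades a linear problem for a non-linear one. A finer question is whether the part of $\sigma(\Aa)$ which originates from $A$ is described by a single \emph{linear} operator in $\Hh_1$. This is so if the corresponding spectral subspace is the graph of a bounded operator $X:\Hh_1\to\Hh_2$. Then $X$ solves a Riccati equation and $S(\lambda)$ has the linear factor $A+BX-\lambda$. This leads to block diagonalisation and to half-range basis properties, see \cite{AL,MeS} and the monograph \cite{Tr}.

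Let $A$ and $D$ be self-adjoint and let $\sigma_1=\sigma(A)$ and $\sigma_2=\sigma(D)$ have distance $d>0$. The graph property is well understood if one of these sets is disjoint from the convex hull of the other, see \cite{DK,KMM07}. For interlacing sets, it is the subject of the \emph{subspace perturbation problem}. Let $T=\diag(A,D)$, let $V$ be bounded and self-adjoint, and let $Q$ be the spectral projection of $T+V$ for the open $d/2$-neighbourhood of $\sigma_1$. Kostrykin, Makarov and Motovilov \cite{KMM03,KMM07} raised two questions.
\begin{enumerate}[label={\rm(Q\arabic*)},leftmargin=12mm]
\item Is $\ran Q$ a graph over $\Hh_1$ whenever $\norm{V}<d/2$?
\item If $V$ is off-diagonal, is this so whenever $\norm{V}<\sqrt3\,d/2$?
\end{enumerate}
These are exactly the conditions under which the two parts of the spectrum cannot collide. Positive answers were obtained for $\norm{V}<cd$ with smaller constants $c$. For (Q1), the admissible constant was raised from $0.388$ in \cite{KMM03} to $0.432$ in \cite{MaS}, $0.4541$ in \cite{AM} and $0.4548$ in \cite{Se18}. For (Q2), it was raised from $0.503$ in \cite{KMM07} to $0.675$ in \cite{MaS} and $0.694$ in \cite{Se16}. The last value in each list is the best one known to us.

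\emph{We answer both questions affirmatively.} Let $P$ be the orthogonal projection onto $\Hh_1$ and $\theta=\arcsin\norm{P-Q}$, so that the graph property is equivalent to $\theta<\pi/2$. In the setting of (Q1), we prove
\begin{equation}\label{eq:intro1}
\theta\le\frac\pi2\,\frac{\norm{V}}{d}<\frac\pi4,
\end{equation}
and equality in the first estimate can occur for every value of $\norm{V}$. The same bound holds for the spectral subspaces of arbitrary non-self-adjoint perturbations with $\norm{V}<d/2$. In the setting of (Q2), we prove
\begin{equation}\label{eq:intro2}
\theta\le\frac\pi2\sqrt{\frac{\norm{V}^2}{d^2}+\frac14}<\frac\pi2 .
\end{equation}

The earlier results rely on the bound for the Sylvester equation due to Bhatia, Davis and McIntosh \cite{BDM}. Its constant $\pi/2$ is optimal \cite{Mc}, and it is the constant in Bohr's inequality \cite{Bo}: a function $z$ without frequencies in $(-d,d)$ satisfies $\norm{z}_\infty\le\frac{\pi}{2d}\norm{z'}_\infty$. This gives $\sin2\theta\le\pi\norm{V}/d$, see \cite{AM,Se14}, which is void for $\norm{V}\ge d/\pi$. The later improvements apply such estimates along the path $T+sV$ and lose as the gap shrinks.

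We use the same spectral gap, but more information on the derivative. The relevant functions obey an inequality $|z'|\le\omega\sqrt{1-z^2}$ of the type introduced by Mandelstam and Tamm \cite{MT}. We show that Bohr's bound then holds for $\arcsin z$ in place of $z$, although $\arcsin z$ need not have a spectral gap. The proof counts sign changes, in the tradition of Sturm, Kolmogorov and H\"ormander's proof \cite{Ho} of Bohr's inequality. It yields $\sin2\theta\le\sin(\pi\norm{V}/d)$, and \eqref{eq:intro1} follows. A second idea is needed for \eqref{eq:intro2}. Shifting $A$ and $D$ against each other by $d$ widens every second gap to length at least $2d$ and closes the others. We apply \eqref{eq:intro1} once for each direction of the shift and multiply the two resulting reflections.

The abstract theorems are stated and proved in Section~\ref{sec:abstract}. Section~\ref{sec:schur} draws the consequences for the matrix \eqref{eq:matrix} and its Schur complement. Section~\ref{sec:singular} treats unbounded couplings acting in a distributional triple as in \cite{Ge}. Section~\ref{sec:examples} contains the examples which show optimality.

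\subsection{Notation and preliminaries}

All Hilbert spaces are complex. We write $\Oo_r(S)$ for the open $r$-neighbourhood of a set $S$ in $\C$, and $E_T$ for the spectral measure of a self-adjoint operator $T$. For orthogonal projections $P$ and $Q$, we set $P^\perp=I-P$ and
\[
\theta(P,Q)=\arcsin\norm{P-Q}\in[0,\pi/2].
\]
Recall that $\norm{P-Q}=\max(\norm{P^\perp Q},\norm{PQ^\perp})$. Moreover, $\theta(P,Q)<\pi/2$ if and only if $\ran Q$ is the graph of some $X\in\Bb(\ran P,\ran P^\perp)$, and then $\norm{X}=\tan\theta(P,Q)$, see \cite{KMM03b}.

A direct sum $\Hh=\Ll_1\dotplus\Ll_2$ of closed subspaces \emph{decomposes} an operator with non-empty resolvent set if both subspaces are invariant under its resolvent. The operator is then the direct sum of its parts in $\Ll_1$ and $\Ll_2$, and its spectrum is the union of their spectra.

A bounded measurable function $z$ on $\R$ has \emph{no frequencies below} $\delta>0$ if $\int_\R zg\dd t=0$ for every $g\in L^1(\R)$ whose Fourier transform $\nu\mapsto\int_\R g(t)\e^{-\ii\nu t}\dd t$ vanishes outside $(-\delta,\delta)$.

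\section{Main abstract results}\label{sec:abstract}

The proofs of the three theorems below are given in Section~\ref{sec:proofs}.

\subsection{Assumptions and definitions}

\begin{asm}\label{asm:I}
Let $A$ and $D$ be self-adjoint, possibly unbounded, operators in $\Hh_1\ne\{0\}$ and $\Hh_2\neq\{0\}$. With $\sigma_1=\sigma(A)$ and $\sigma_2=\sigma(D)$, assume that
\[
\dist(\sigma_1,\sigma_2)\ge d>0.
\]
Let $T=\diag(A,D)$, let $P$ be the orthogonal projection of $\Hh=\Hh_1\oplus\Hh_2$ onto $\Hh_1$, and let $J=2P-I$.\hfill//
\end{asm}

Every self-adjoint operator whose spectrum splits into two parts at positive distance is of this form.

\begin{defi}\label{def:cells}
A \emph{separating gap} is a bounded component $(\alpha,\beta)$ of $\R\setminus\sigma(T)$ with one endpoint in $\sigma_1$ and the other in $\sigma_2$. Let $\Cc_+$ be the set of midpoints of the separating gaps with $\alpha\in\sigma_1$, let $\Cc_-$ be the set of midpoints of those with $\alpha\in\sigma_2$, and let $\Cc=\Cc_+\cup\Cc_-$. The components of $\R\setminus\Cc$ are called \emph{cells}. For $i=1,2$, let $\Sigma_i$ be the union of the cells which meet $\sigma_i$.\hfill//
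\end{defi}

The set $\Cc$ is discrete and $\dist(\Cc,\sigma(T))\ge d/2$. There is a separating gap between any point of $\sigma_1$ and any point of $\sigma_2$. Hence each cell meets exactly one of the sets $\sigma_i$, neighbouring cells meet different ones, and
\begin{equation}\label{eq:cells}
\Oo_{d/2}(\sigma_i)\cap\R\subset\Sigma_i,\qquad i=1,2.
\end{equation}

\subsection{Self-adjoint perturbations}

Our first theorem answers (Q1).

\begin{thm}\label{thm:general}
Let Assumption~{\rm\ref{asm:I}} hold, let $V=V^*\in\Bb(\Hh)$ satisfy $\norm{V}<d/2$ and let $Q=E_{T+V}(\Oo_{d/2}(\sigma_1))$. Then
\[
\theta(P,Q)\le\frac\pi2\,\frac{\norm{V}}{d}<\frac\pi4 .
\]
\end{thm}

\begin{rem}
Let $V\ge0$ and $\norm{V}<d$. Theorem~\ref{thm:general} applies to $V-\norm{V}/2$. It bounds the angle between $P$ and $E_{T+V}(\sigma_1+[0,\norm{V}])$ by $\pi\norm{V}/(4d)$. This settles the semidefinite version of the problem posed in \cite{Se19}.\hfill//
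\end{rem}

The next theorem answers (Q2). The spectral inclusion in it is known from \cite{KMM07}.

\begin{thm}\label{thm:offdiag}
Let Assumption~{\rm\ref{asm:I}} hold and let $\Aa$ be as in \eqref{eq:matrix} with $B\in\Bb(\Hh_2,\Hh_1)$, $C=B^*$ and $\norm{B}<\sqrt3\,d/2$. Then $\sigma(\Aa)\subset\Oo_{d/2}(\sigma_1)\cup\Oo_{d/2}(\sigma_2)$, and $Q=E_\Aa(\Oo_{d/2}(\sigma_1))$ satisfies
\[
\theta(P,Q)\le\frac\pi2\sqrt{\frac{\norm{B}^2}{d^2}+\frac14}<\frac\pi2 .
\]
\end{thm}

\subsection{Non-self-adjoint perturbations}

The estimate of Theorem~\ref{thm:general} does not depend on the symmetry of $V$.

\begin{thm}\label{thm:nsa}
Let Assumption~{\rm\ref{asm:I}} hold and let $V\in\Bb(\Hh)$ satisfy $\norm{V}<d/2$. Then there is a direct sum $\Hh=\Ll_1\dotplus\Ll_2$ which decomposes $T+V$ and has the following properties.
\begin{enumerate}
\item The part of $T+V$ in $\Ll_i$ has the spectrum $\sigma(T+V)\cap\Oo_{d/2}(\sigma_i)$.
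\item $\Ll_1$ is the graph of some $X\in\Bb(\Hh_1,\Hh_2)$ and $\Ll_2$ is the graph of some $Y\in\Bb(\Hh_2,\Hh_1)$, where
\[
\max(\norm{X},\norm{Y})\le\tan\Big(\frac\pi2\,\frac{\norm{V}}{d}\Big)<1.
\]
\end{enumerate}
\end{thm}

An unconditional decomposition into spectral subspaces was obtained for $\norm{V}<d/2$ by Motovilov and Shkalikov \cite{MoS}. The new part of Theorem~\ref{thm:nsa} is (ii).

\subsection{Technical lemmas}

We begin with the non-linear Bohr inequality.

\begin{lem}\label{lem:bohr}
Let $\delta>0$ and $\omega\ge0$. Let $z\in C^1(\R)$ take values in $[-1,1]$, have no frequencies below $\delta$ and satisfy
\begin{equation}\label{eq:speed}
|z'|\le\omega\sqrt{1-z^2}.
\end{equation}
Then
\[
\arcsin|z(t)|\le\frac\pi2\,\frac\omega\delta,\qquad t\in\R.
\]
\end{lem}

\begin{proof}
We may assume that $\omega>0$, $t=0$ and $z(0)\ge0$. Fix $\varrho\in(0,1)$. Set $h=\pi/\delta$ and $L=2Nh$ with a large integer $N$.

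\emph{Step 1: periodisation.} Let $w(t)=(\sin(\pi t)/(\pi t))^2$. Its Fourier transform vanishes outside $(-2\pi,2\pi)$, and
\[
\sum_{k\in\Z}w(t+k)=1,\qquad K:=\sup_{t\in\R}\sum_{k\in\Z}|w'(t+k)|<\infty.
\]
Define the $L$-periodic $C^1$ function
\[
y(t)=\varrho\sum_{k\in\Z}w(t/L+k)\,z(t+kL).
\]
Then $|y|\le\varrho$ and $y(0)=\varrho z(0)$. Since $2\pi N/L=\delta$, we have
\begin{equation}\label{eq:orth}
\int_0^Ly(t)\e^{-2\pi\ii jt/L}\dd t=\varrho\int_\R z(t)\,w(t/L)\e^{-2\pi\ii jt/L}\dd t=0,\qquad|j|\le N-1.
\end{equation}
By \eqref{eq:speed} and the concavity of $x\mapsto\sqrt{1-x^2}$,
\[
|y'|\le\omega\sqrt{\varrho^2-y^2}+K/L\le\omega\sqrt{1-y^2}-\omega(1-\varrho)+K/L.
\]
We choose $N$ so large that $K/L\le\omega(1-\varrho)$. Then $\varphi=\arcsin y$ satisfies $|\varphi'|\le\omega$.

\emph{Step 2: counting sign changes.} Let $m=\varphi(0)<\pi/2$ and suppose that $m>\omega h/2$. Let $\tau$ be the $2h$-periodic function with
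\[
\tau(t)=m\,(1-2|t|/h),\qquad|t|\le h.
\]
Since $\tau(t+h)=-\tau(t)$, the $2h$-periodic function $\sin\tau$ has mean zero. It therefore satisfies the same orthogonality relations \eqref{eq:orth} as $y$. Thus $f=y-\sin\tau$ is orthogonal to all $L$-periodic trigonometric polynomials of degree at most $N-1$.

Both $\varphi$ and $\tau$ take values in $[-\pi/2,\pi/2]$, so $f$ has the same sign as $\varphi-\tau$. The slopes $\pm2m/h$ of $\tau$ exceed $\omega$ in modulus. Hence $\varphi-\tau$ is strictly monotone on each of the $2N$ arcs $[kh,(k+1)h]$ of the circle $\R/L\Z$, and it has at most one zero on each of them. It vanishes at $0$, decreases on $[-h,0]$ and increases on $[0,h]$. So it does not change sign at $0$, and it has no further zero on these two arcs.

Consequently, $f$ has finitely many zeros on the circle and changes sign at points $t_1,\dots,t_{2n}$ with $0\le n\le N-1$. The function
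\[
p(t)=\prod_{i=1}^{2n}\sin\frac{\pi(t-t_i)}{L}
\]
is an $L$-periodic trigonometric polynomial of degree $n$. The product $fp$ has constant sign and does not vanish identically, which contradicts $\int_0^Lfp\dd t=0$.

We have shown that $\arcsin(\varrho z(0))=m\le\omega h/2=\pi\omega/(2\delta)$. Now let $\varrho\to1$.
\end{proof}

For a unitary operator $U$, let
\[
\ell(U)=\sup_{\norm{u}=1}\arccos\re\iprod{Uu}{u}=\max\{|\arg\zeta|:\zeta\in\sigma(U)\}\in[0,\pi].
\]
This number is unchanged under unitary conjugation and under $U\mapsto U^*$. Since $\arccos\re\iprod{u}{v}$ is the geodesic distance on the unit sphere, we also have
\begin{equation}\label{eq:subadd}
\ell(U_1U_2)\le\ell(U_1)+\ell(U_2).
\end{equation}

\begin{lem}\label{lem:angle}
Let $P$ and $Q$ be orthogonal projections, $J=2P-I$, $R=2Q-I$ and $\theta=\theta(P,Q)$. Then $\ell(JR)=2\theta$ and $\sin2\theta\le\norm{P^\perp RP}$.
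\end{lem}

\begin{proof}
From $J-R=2(P-Q)$ we get $\re(JR)=I-2(P-Q)^2$. The minimum of the spectrum of this operator is $\cos2\theta$, which proves the first claim. In particular, one of the points $\e^{\pm2\ii\theta}$ lies in $\sigma(JR)$, so $\sin2\theta\le\norm{\im(JR)}$. Finally, $\ii\im(JR)=PRP^\perp-P^\perp RP$ has norm $\norm{P^\perp RP}$.
\end{proof}

The following proposition sharpens the generic $\sin\theta$ and $\sin2\theta$ theorems of \cite{BDM} and \cite{AM,Se14}.

\begin{prop}\label{prop:estimates}
Let $T$ be self-adjoint, let $W=W^*$ be bounded and let $\widetilde T=T+W$.
\begin{enumerate}
\item If $S,\widetilde S\subset\R$ are Borel sets with $\dist(S,\widetilde S)\ge\delta>0$, then
\[
\arcsin\norm{E_{\widetilde T}(\widetilde S)E_T(S)}\le\frac\pi2\,\frac{\norm{W}}\delta .
\]
\item Let $T$ and $P$ be as in Assumption~{\rm\ref{asm:I}} and let $\norm{W}\le v<d/2$. If $Q$ is an orthogonal projection whose range reduces $\widetilde T$, then
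\[
\theta(P,Q)\notin\Big(\theta_0,\frac\pi2-\theta_0\Big),\qquad\theta_0:=\frac\pi2\,\frac vd<\frac\pi4 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We first record two standard facts. For a unit vector $\psi$, set
\[
\phi_\psi(t)=\e^{\ii t\widetilde T}\e^{-\ii tT}\psi.
\]
By Duhamel's formula, $\phi_\psi$ is a $C^1$ curve of unit vectors with derivative $\ii\,\e^{\ii t\widetilde T}W\e^{-\ii tT}\psi$. Hence
\begin{equation}\label{eq:curve}
\norm{\phi_\psi'}\le\norm{W},\qquad\re\iprod{\phi_\psi'}{\phi_\psi}=0 .
\end{equation}
Next, let $T_1,T_2$ be self-adjoint and let $K$ be bounded. Let $\xi\in\ran E_{T_1}(S_1)$ and $\eta\in\ran E_{T_2}(S_2)$, where $\dist(S_1,S_2)\ge\delta$. Then
\begin{equation}\label{eq:gap}
t\mapsto\re\iprod{K\e^{-\ii tT_1}\xi}{\e^{-\ii tT_2}\eta}\quad\text{has no frequencies below }\delta.
\end{equation}
Indeed, replace the spectral integrals by Riemann sums with nodes in $S_1$ and $S_2$. This exhibits the function as a bounded pointwise limit of finite combinations of exponentials $\e^{\ii\nu t}$ with $|\nu|\ge\delta$, and dominated convergence applies.

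(i) Let $\xi\in\ran E_T(S)$ and $\eta\in\ran E_{\widetilde T}(\widetilde S)$ be unit vectors. By \eqref{eq:gap}, the function $z(t)=\re\iprod{\phi_\xi(t)}{\eta}$ has no frequencies below $\delta$. By \eqref{eq:curve},
\[
|z'|=|\re\iprod{\phi_\xi'}{\eta-z\phi_\xi}|\le\norm{W}\,\norm{\eta-z\phi_\xi}=\norm{W}\sqrt{1-z^2}.
\]
Apply Lemma~\ref{lem:bohr} at $t=0$ and take the supremum over $\xi$ and $\eta$.

(ii) The reflection $R=2Q-I$ commutes with $\e^{\ii t\widetilde T}$. For a unit vector $\psi$, we thus have
\[
r_\psi(t):=\iprod{R\e^{-\ii tT}\psi}{\e^{-\ii tT}\psi}=\iprod{R\phi_\psi(t)}{\phi_\psi(t)}.
\]
Since $\norm{(R-r_\psi)\phi_\psi}^2=1-r_\psi^2$, it follows from \eqref{eq:curve} that
\[
|r_\psi'|=2\,|\re\iprod{\phi_\psi'}{(R-r_\psi)\phi_\psi}|\le2v\sqrt{1-r_\psi^2}.
\]
Let $\xi\in\Hh_1$ and $\eta\in\Hh_2$ be unit vectors and $\psi_\pm=(\xi\pm\eta)/\sqrt2$. Then
\[
z(t):=\re\iprod{R\e^{-\ii tT}\xi}{\e^{-\ii tT}\eta}=\tfrac12\big(r_{\psi_+}(t)-r_{\psi_-}(t)\big).
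\]
By \eqref{eq:gap}, $z$ has no frequencies below $d$. As $z$ is the mean of $r_{\psi_+}$ and $-r_{\psi_-}$, concavity gives
\[
|z'|\le v\Big(\sqrt{1-r_{\psi_+}^2}+\sqrt{1-r_{\psi_-}^2}\Big)\le2v\sqrt{1-z^2}.
\]
Lemma~\ref{lem:bohr} yields $\arcsin|z(0)|\le\pi v/d=2\theta_0<\pi/2$. Taking the supremum over $\xi$ and $\eta$ and using Lemma~\ref{lem:angle}, we obtain
\[
\sin2\theta(P,Q)\le\norm{P^\perp RP}\le\sin2\theta_0 .\qedhere
\]
\end{proof}

\subsection{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:general}}]
Let $v=\norm{V}$. For $s\in[0,1]$, set $Q_s=E_{T+sV}(\Oo_{d/2}(\sigma_1))$. The spectrum of $T+sV$ lies in the union of the closed $v$-neighbourhoods of $\sigma_1$ and $\sigma_2$. These two sets have distance at least $d-2v>0$. Proposition~\ref{prop:estimates}~(i), applied to $Q_s^\perp Q_{s'}$ and to $Q_sQ_{s'}^\perp$, shows that
\[
\norm{Q_s-Q_{s'}}\le\frac\pi2\,\frac{v\,|s-s'|}{d-2v}.
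\]
Hence $s\mapsto\theta(P,Q_s)$ is continuous. It vanishes at $s=0$, and by Proposition~\ref{prop:estimates}~(ii) it avoids the non-empty interval $(\theta_0,\pi/2-\theta_0)$. Therefore $\theta(P,Q_1)\le\theta_0$.
\end{proof}

We deduce Theorem~\ref{thm:offdiag} from the following more general statement, which is used again in Section~\ref{sec:singular}.

\begin{prop}\label{prop:shifts}
Let Assumption~{\rm\ref{asm:I}} hold and let $V=V^*\in\Bb(\Hh)$ satisfy
\[
\norm{V+\tfrac d2J}\le r,\qquad\norm{V-\tfrac d2J}\le r,\qquad r<d.
\]
Then $\Cc\subset\rho(T+V)$, and $Q=E_{T+V}(\Sigma_1)$ satisfies $\theta(P,Q)\le\pi r/(2d)$.
\end{prop}

\begin{proof}
Let $T_\pm=T\mp\frac d2J$. Then
\[
\sigma(T_\pm)=(\sigma_1\mp\tfrac d2)\cup(\sigma_2\pm\tfrac d2),\qquad\norm{(T+V)-T_\pm}\le r.
\]
Consider a separating gap $(\alpha,\beta)$ with $\alpha\in\sigma_1$ and $\beta\in\sigma_2$. To the left of it, the points of $\sigma_1$ are at most $\alpha$ and those of $\sigma_2$ are at most $\alpha-d$. The passage from $T$ to $T_+$ therefore moves all of them into $(-\infty,\alpha-d/2]$. Likewise, it moves all points of $\sigma(T)$ to the right of the gap into $[\beta+d/2,\infty)$. The gaps with midpoint in $\Cc_-$ behave in the same way under the passage to $T_-$. Thus
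\begin{equation}\label{eq:wide}
(\alpha-\tfrac d2,\beta+\tfrac d2)\subset\rho(T_\pm)\qquad\text{if }\ \tfrac12(\alpha+\beta)\in\Cc_\pm,
\end{equation}
and no spectral point changes sides with respect to a point of $\Cc_\pm$. In particular, $\dist(\Cc_\pm,\sigma(T_\pm))\ge d>r$, so that $\Cc\subset\rho(T+V)$.

Choose locally constant functions $s_\pm:\R\setminus\Cc_\pm\to\{-1,1\}$ which change sign at every point of $\Cc_\pm$. Their product changes sign at every point of $\Cc$. We can thus normalise them so that $s_+s_-=1$ on $\Sigma_1$ and $s_+s_-=-1$ on $\Sigma_2$. Define the reflections
\[
J_\pm=s_\pm(T)=s_\pm(T_\pm),\qquad R_\pm=s_\pm(T+V).
\]
Then $J=J_+J_-$ and $R:=2Q-I=R_-R_+$.

The two parts of $\sigma(T_+)$ on which $s_+$ equals $1$ and $-1$ have distance at least $2d$, and $s_+$ is constant on every open interval of radius $d$ centred in $\sigma(T_+)$. Apply Theorem~\ref{thm:general} to $T_+$, with $2d$ in place of $d$ and with the perturbation $V+\frac d2J$. Together with Lemma~\ref{lem:angle} and the same argument for $T_-$, this gives
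\[
\ell(J_\pm R_\pm)\le\frac{\pi r}{2d}.
\]
If $\Cc_\pm$ is empty, then $J_\pm R_\pm=I$ and this estimate is trivial. Finally,
\[
R_+(JR)R_+=(R_+J_+)(J_-R_-).
\]
By Lemma~\ref{lem:angle} and \eqref{eq:subadd}, we conclude that $2\theta(P,Q)=\ell(JR)\le\pi r/d$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:offdiag}}]
The operator $V=\Aa-T$ anticommutes with $J$, so $(V\pm\frac d2J)^2=V^2+d^2/4$. Hence Proposition~\ref{prop:shifts} applies with
\[
r=\sqrt{\norm{B}^2+d^2/4}<d.
\]
It gives the claimed bound for $E_\Aa(\Sigma_1)$. In view of \eqref{eq:cells}, only the spectral inclusion remains to be checked.

Let $\lambda\in\R$ with $\dist(\lambda,\sigma(T))\ge d/2$. If $\lambda$ lies in a separating gap, then \eqref{eq:wide} gives $\dist(\lambda,\sigma(T_\pm))\ge d>r$ for one of the two signs, so $\lambda\in\rho(\Aa)$. Otherwise, the points of $\sigma(T)$ adjacent to $\lambda$ belong to the same set $\sigma_i$. The distance from $\lambda$ to the other set is then at least $3d/2$, and
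\[
\norm{(A-\lambda)^{-1}B(D-\lambda)^{-1}B^*}\le\frac{4\norm{B}^2}{3d^2}<1.
\]
Thus $S(\lambda)$ is boundedly invertible, and again $\lambda\in\rho(\Aa)$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:nsa}}]
Let $v=\norm{V}$, $\theta_0=\pi v/(2d)$ and $T_s=T+sV$ for $s\in[0,1]$. By a Neumann series, $\sigma(T_s)$ lies in the closed $v$-neighbourhood of $\sigma(T)$.

\emph{Step 1: projections for the cells.} Let $c\in\Cc$. A vertical strip around $c+\ii\R$ belongs to $\rho(T_s)$. On this strip, the resolvents of $T_s$ and $T$ differ by $O((1+|\im\lambda|)^{-2})$. By the dichotomy theorem \cite[Thm.~1.1]{LT}, see also \cite[Sec.~2.7]{Tr}, the operator
\[
E_c(s)=E_T((-\infty,c))-\frac1{2\pi}\int_\R\big[(T_s-c-\ii t)^{-1}-(T-c-\ii t)^{-1}\big]\dd t
\]
is a bounded projection whose range and kernel decompose $T_s$. The spectra of the two parts lie in $\{\re\lambda<c\}$ and $\{\re\lambda>c\}$, respectively.

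The projections $E_c(s)$ are norm continuous in $s$. They commute with each other, because $2E_c(s)-I$ is a strong principal value integral of the resolvent of $T_s$. For $c<c'$, the projection $E_c(s)(I-E_{c'}(s))$ vanishes at $s=0$, and hence for all $s$. Set $E_{-\infty}=0$ and $E_\infty=I$. For a cell $\Delta=(c,c')$, let $E_\Delta(s)=E_{c'}(s)-E_c(s)$. These are mutually disjoint projections. The part of $T_s$ in $\ker E_\Delta(s)$ has no spectrum in the strip $\Delta+\ii\R$.

\emph{Step 2: the angle estimate.} Let $\Lambda$ be a finite, non-empty family of cells contained in $\Sigma_1$. Let $Q_\Lambda(s)$ be the \emph{orthogonal} projection onto the range $\Ll$ of $\sum_{\Delta\in\Lambda}E_\Delta(s)$. It is norm continuous in $s$, see \cite[Thm.~I.6.35]{Ka}. Moreover, $P_\Lambda:=Q_\Lambda(0)$ is the spectral projection of $T$ for a part of $\sigma(T)$ at distance at least $d$ from the rest.

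Fix $s$, write $Q=Q_\Lambda(s)$ and set
\[
W=s\,(Q^\perp VQ+QV^*Q^\perp).
\]
Then $W=W^*$ and $\norm{W}\le v$. Since $Q^\perp(W-sV)Q=0$, the operator $W-sV$ leaves $\Ll$ invariant, and so does the resolvent of $T_s$. We have $T+W=T_s+(W-sV)$, so a Neumann series shows that $(T+W\pm\ii y)^{-1}$ leaves $\Ll$ invariant for large $y$ and both signs. Therefore $\Ll$ reduces the self-adjoint operator $T+W$.

By Proposition~\ref{prop:estimates}~(ii), the angle $\theta(P_\Lambda,Q_\Lambda(s))$ avoids $(\theta_0,\pi/2-\theta_0)$. It is continuous in $s$ and vanishes at $s=0$, so
\begin{equation}\label{eq:finite}
\norm{P_\Lambda-Q_\Lambda(1)}\le\sin\theta_0 .
\end{equation}

\emph{Step 3: passage to all cells.} For $i=1,2$, let $\Ll_i$ be the closed linear span of the subspaces $\ran E_\Delta(1)$ with $\Delta\subset\Sigma_i$. It is invariant under the resolvent of $T+V$. Let $\Lambda$ increase to the family of all cells in $\Sigma_1$. Then $P_\Lambda$ converges strongly to $P$, and $Q_\Lambda(1)$ converges strongly to the orthogonal projection onto $\Ll_1$. The bound \eqref{eq:finite} persists in the limit, so $\Ll_1$ is the graph of an operator $X$ with $\norm{X}\le\tan\theta_0<1$. The same argument applies to $\Ll_2$, which proves (ii). Since $X$ and $Y$ are strict contractions, the operator
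\begin{equation}\label{eq:W}
\Ww=\begin{pmatrix}I&Y\\X&I\end{pmatrix}
\end{equation}
is boundedly invertible. This means that $\Hh=\Ll_1\dotplus\Ll_2$.

For a cell $\Delta\subset\Sigma_2$, we have $\Ll_1\subset\ker E_\Delta(1)$, and thus
\[
\ker E_\Delta(1)=\Ll_1\dotplus(\Ll_2\cap\ker E_\Delta(1)).
\]
By Step~1, the part of $T+V$ in $\Ll_1$ has no spectrum in $\Delta+\ii\R$. These strips cover $\Oo_{d/2}(\sigma_2)$. The same holds with the indices exchanged, and (i) follows.
\end{proof}

\section{Block diagonalisation and factorisation of the Schur complement}\label{sec:schur}

We return to the matrix \eqref{eq:matrix}. The theorem below upgrades the pointwise spectral equivalence between $\Aa$ and $S(\cdot)$ to a linearisation of $S(\cdot)$ in the space $\Hh_1$ itself. For arbitrarily interlacing spectra, the contraction argument in \cite{AMM,AMS} solves the Riccati equation under the condition $\norm{B}\norm{C}<d^2/\pi^2$. The step from graph subspaces to (i)--(iii) is classical, cf.\ \cite{Tr}.

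\begin{thm}\label{thm:schur}
Let Assumption~{\rm\ref{asm:I}} hold and let $\Aa$ be as in \eqref{eq:matrix} with bounded $B$ and $C$. Assume that
\[
\text{\rm(a)}\quad C=B^*\ \text{ and }\ \norm{B}<\tfrac{\sqrt3}2\,d,\qquad\text{or}\qquad\text{\rm(b)}\quad\norm{B}\norm{C}<\tfrac14d^2.
\]
Then there exist $X\in\Bb(\Hh_1,\Hh_2)$ and $Y\in\Bb(\Hh_2,\Hh_1)$ with the following properties, where $Z_1=A+BX$ and $Z_2=D+CY$.
\begin{enumerate}
\item The operator $\Ww$ in \eqref{eq:W} is boundedly invertible and
\[
\Ww^{-1}\Aa\Ww=\diag(Z_1,Z_2),\qquad\sigma(Z_i)=\sigma(\Aa)\cap\Oo_{d/2}(\sigma_i).
\]
\item $X\dom A\subset\dom D$ and $XA-DX+XBX=C$ on $\dom A$.
\item For $\lambda\in\Oo_{d/2}(\sigma_1)$, the operator $M(\lambda)=I-B(D-\lambda)^{-1}X$ is boundedly invertible and
\[
S(\lambda)=M(\lambda)(Z_1-\lambda).
\]
\end{enumerate}
\end{thm}

\begin{proof}
In both cases, $\Aa$ is decomposed by the graphs $\Ll_1$ and $\Ll_2$ of bounded operators $X$ and $Y$, and its parts have the spectra stated in (i). In case (a), take $\Ll_1=\ran Q$ and $\Ll_2=\ran Q^\perp$ from Theorem~\ref{thm:offdiag}. In case (b), choose $\tau>0$ with $\tau\norm{B}<d/2$ and $\norm{C}/\tau<d/2$. Then apply Theorem~\ref{thm:nsa} to $G^{-1}\Aa G$ with $G=\diag(I,\tau I)$, and note that $G$ maps graphs to graphs.

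Projection onto $\Hh_1$ turns the part of $\Aa$ in $\Ll_1$ into the restriction $Z$ of $Z_1$ to $\{f\in\dom A:Xf\in\dom D\}$. For large $y$, the operator $Z-\ii y$ is surjective and $Z_1-\ii y$ is injective. Hence $Z=Z_1$, that is, $X\dom A\subset\dom D$. The invariance of $\Ll_1$ now reads
\begin{equation}\label{eq:riccati}
C+DX=XZ_1\quad\text{on }\dom A,
\end{equation}
which is (ii). The same argument applies to $\Ll_2$, and (i) follows.

Let $\lambda\in\Oo_{d/2}(\sigma_1)\subset\rho(D)$. By \eqref{eq:riccati}, we have $C=X(Z_1-\lambda)-(D-\lambda)X$ on $\dom A$. Inserting this into $S(\lambda)$ gives the factorisation in (iii). The operator $M(\lambda)$ is boundedly invertible if and only if $I-XB(D-\lambda)^{-1}$ is, that is, if and only if $\lambda\in\rho(D-XB)$. The triangular matrix
\[
\begin{pmatrix}I&0\\-X&I\end{pmatrix}\Ww=\begin{pmatrix}I&Y\\0&I-XY\end{pmatrix}
\]
is boundedly invertible and maps $\dom\Aa$ onto itself. By (i) and (ii), it transforms $\diag(Z_1,Z_2)$ into $\left(\begin{smallmatrix}Z_1&B\\0&D-XB\end{smallmatrix}\right)$. Thus $D-XB$ is similar to $Z_2$, and $\lambda\in\rho(Z_2)$ by (i).
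\end{proof}

\begin{cor}
In case {\rm(a)}, suppose that $\ran E_\Aa(\Oo_{d/2}(\sigma_1))$ has an orthonormal basis of eigenvectors $(f_k,g_k)$ of $\Aa$ with eigenvalues $\lambda_k$. Then $S(\lambda_k)f_k=0$, and the vectors $f_k$ form a Riesz basis of $\Hh_1$.
\end{cor}

\begin{proof}
The projection onto $\Hh_1$ is an isomorphism on the graph of $X$, and $Z_1f_k=\lambda_kf_k$.
\end{proof}

\section{Operator matrices with singular coupling}\label{sec:singular}

We now allow $B$ to be unbounded. As in \cite{Ge}, it need not act between $\Hh_2$ and $\Hh_1$ at all, and the matrix is defined by restriction from a triple $\Dd\subset\Hh\subset\Dd^*$. The natural hypothesis is then a \emph{relative} separation of the spectra, cf.\ \cite{GV}.

\subsection{Assumptions and main result}

\begin{asm}\label{asm:II}
Let $A$ and $D$ be self-adjoint and uniformly positive in $\Hh_1\neq\{0\}$ and $\Hh_2\neq\{0\}$. Set $\Dd_1=\dom A^{1/2}$ and $\Dd_2=\dom D^{1/2}$.
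\begin{enumerate}
\item There is $\gamma>0$ with $|\log(\lambda/\mu)|\ge\gamma$ for all $\lambda\in\sigma(A)$ and $\mu\in\sigma(D)$.
\item The operator $B\in\Bb(\Dd_2,\Dd_1^*)$ satisfies, for some $b\in[0,1)$,
\[
|(Bg,f)_{\Dd_1^*\times\Dd_1}|\le b\,\norm{A^{1/2}f}\,\norm{D^{1/2}g},\qquad f\in\Dd_1,\ g\in\Dd_2.\tag*{//}
\]
\end{enumerate}
\end{asm}

The matrix \eqref{eq:matrix} with $C=B^*$ maps $\Dd=\Dd_1\oplus\Dd_2$ boundedly into its anti-dual $\Dd^*$. Let $\Aa_0$ be its restriction to $\{u\in\Dd:\Aa u\in\Hh\}$. This is the uniformly positive self-adjoint operator associated with the closed form
\[
\mathbf a[(f,g)]=\norm{A^{1/2}f}^2+\norm{D^{1/2}g}^2+2\re(Bg,f)_{\Dd_1^*\times\Dd_1}.
\]
The operator $T=\diag(\log A,\log D)$ satisfies Assumption~\ref{asm:I} with $d=\gamma$. Let $\Cc$ and $\Sigma_1$ be the sets from Definition~\ref{def:cells} for this $T$. Thus $\exp(\Cc)$ consists of the geometric midpoints of the gaps which separate $\sigma(A)$ from $\sigma(D)$.

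\begin{thm}\label{thm:singular}
Let Assumption~{\rm\ref{asm:II}} hold, let $\kappa=\sqrt{1-b^2}$ and assume that
\begin{equation}\label{eq:threshold}
r:=\arcosh\frac{\cosh(\gamma/2)}{\kappa}<\gamma .
\end{equation}
Then $\kappa\exp(\Cc)\subset\rho(\Aa_0)$, and $Q=E_{\Aa_0}(\kappa\exp(\Sigma_1))$ satisfies
\[
\theta(P,Q)\le\frac\pi2\,\frac r\gamma<\frac\pi2 .
\]
In particular, $\ran Q$ is the graph of a bounded operator from $\Hh_1$ to $\Hh_2$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:singular}}

\begin{lem}\label{lem:log}
Let $H_1$ and $H_2$ be uniformly positive self-adjoint operators with the same form domain, and let $\e^{-r}H_1\le H_2\le\e^rH_1$ in the form sense. Then $\log H_2=\log H_1+W$ with $W=W^*$ and $\norm{W}\le r$.
\end{lem}

\begin{proof}
For $u$ in the common form domain and $s\in[0,1]$, the Heinz inequality gives
\[
\e^{-rs}\norm{H_1^{s/2}u}^2\le\norm{H_2^{s/2}u}^2\le\e^{rs}\norm{H_1^{s/2}u}^2 .
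\]
Differentiating at $s=0$, we see that the forms of $\log H_2$ and $\log H_1$ at $u$ differ by at most $r\norm{u}^2$. The common form domain is a form core for both logarithms, so the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:singular}}]
Let $T_\pm=T\mp\frac\gamma2J$, so that $\exp T_\pm=\diag(\e^{\mp\gamma/2}A,\e^{\pm\gamma/2}D)$. For $(f,g)\in\Dd$, set
\[
x=\e^{\mp\gamma/4}\norm{A^{1/2}f},\qquad y=\e^{\pm\gamma/4}\norm{D^{1/2}g}.
\]
The form of $\exp T_\pm$ at $(f,g)$ equals $x^2+y^2$, whereas
\[
\big|\mathbf a[(f,g)]-\e^{\pm\gamma/2}x^2-\e^{\mp\gamma/2}y^2\big|\le2bxy .
\]
A symmetric $2\times2$ matrix with diagonal entries $\e^{\gamma/2}$, $\e^{-\gamma/2}$ and off-diagonal entries $b$ or $-b$ has trace $2\cosh(\gamma/2)$ and determinant $\kappa^2$. Its eigenvalues are therefore $\kappa\e^{r}$ and $\kappa\e^{-r}$. Hence
\[
\e^{-r}\exp T_\pm\le\kappa^{-1}\Aa_0\le\e^{r}\exp T_\pm .
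\]
By Lemma~\ref{lem:log}, we have $\log(\kappa^{-1}\Aa_0)=T+V$, where $V$ is bounded and self-adjoint with $\norm{V\pm\frac\gamma2J}\le r$. The claims follow from Proposition~\ref{prop:shifts}.
\end{proof}

\section{Optimality}\label{sec:examples}

\begin{exple}
We show that the angle bound in Theorems~\ref{thm:general} and~\ref{thm:nsa} is attained. Let $\Hh=L^2(\R/2\pi\Z)$ and $T=-\ii\,\mathrm d/\mathrm dx$. Let $\Hh_1$ and $\Hh_2$ consist of the $\pi$-periodic and the $\pi$-antiperiodic functions, respectively. Then $\sigma_1=2\Z$, $\sigma_2=2\Z+1$ and $d=1$, and $J$ is the translation by $\pi$. Spectra of this type also underlie the optimality result of \cite{Mc}.

For $v\in[0,1/2)$, let $\varphi(x)=v(\pi/2-|x|)$ for $|x|\le\pi$, and let $V$ be the multiplication by $\varphi'$. Then $\norm{V}=v$ and $T+V=\e^{-\ii\varphi}T\e^{\ii\varphi}$. Since $\varphi(x+\pi)=-\varphi(x)$, the perturbation $V$ is off-diagonal and
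\[
2Q-I=\e^{-\ii\varphi}J\e^{\ii\varphi}=\e^{-2\ii\varphi}J .
\]
By Lemma~\ref{lem:angle}, $\theta(P,Q)=\norm{\varphi}_\infty=\pi v/2$.

The same computation is valid for $v<\sqrt3/2$. In Theorem~\ref{thm:offdiag}, the largest possible angle is thus exactly $\pi\norm{B}/(2d)$ for $\norm{B}<d/2$. For larger $\norm{B}$, it lies between this value and the bound of that theorem, and we have not determined it.\hfill//
\end{exple}

\begin{exple}
The thresholds cannot be improved either. The first two cases below go back to \cite{KMM03,KMM07}.
\begin{enumerate}
\item Let $T=\diag(0,d)$ and $V=\diag(d/2,-d/2)$. Then $\norm{V}=d/2$ and $T+V=d/2$, so $Q=0$ in Theorem~\ref{thm:general}.
\item Let $A=\diag(-3/2,1/2)$, $D=A+I$ and $B=C=(\sqrt3/2)I$ in $\C^2$, so that $d=1$. The eigenvalues of $\Aa$ are $-2,0,0,2$, so $Q=0$ in Theorem~\ref{thm:offdiag}.
\item Let $A=0$, $D=d$ and $B=-C=d/2$ in $\C$. Then $\Aa$ has a non-trivial Jordan block. The constant in Theorem~\ref{thm:schur}~(b) is therefore optimal.
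\item Let $A=\diag(1,\e^{2\gamma})$, $D=\e^\gamma A$ and $B=b\,\e^{\gamma/2}A$ in $\C^2$. The eigenvalues of $\Aa_0$ are $\kappa\e^{\gamma/2\pm r}$ and $\kappa\e^{5\gamma/2\pm r}$. For $r=\gamma$, two of them collide at $\kappa\e^{3\gamma/2}\in\kappa\exp(\Cc)$, so \eqref{eq:threshold} is optimal.\hfill//
\end{enumerate}
\end{exple}

\end{document}
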